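\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathfrak{W}}
\DeclareMathOperator{\Hess}{Hess}
\title{Wreath products, pinched curvature, and coarse embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a Riemannian counterpart of Genevois' diadem product of median spaces, and we use it to show that negative curvature, however tightly pinched, does not force coarse embeddability into Hilbert space when the dimension is left free. More precisely, there is a finitely generated group that does not coarsely embed into a Hilbert space but that, for every $\epsilon>0$, acts metrically properly on an infinite-dimensional Hadamard manifold with curvature in $[-1-\epsilon,-1]$. As further applications, we prove that the class of groups acting metrically properly on complete CAT(0) spaces is stable under wreath products, and under extensions whose quotient is, for instance, a-T-menable or discrete in $\mathrm{GL}_n(\R)$.
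\end{abstract}

\tableofcontents

\section{Introduction}

A map $\phi$ between metric spaces is a \emph{coarse embedding} if there are non-decreasing \emph{control functions} $\rho_\pm$ tending to infinity such that
$$\rho_-(d(x,y)) \leq d(\phi(x),\phi(y)) \leq \rho_+(d(x,y)) \text{ for all $x,y$.}$$
Two classical conditions on a finitely generated group imply the Novikov conjecture. One is to act properly on a Hadamard manifold \cite{Kas}; the other is to coarsely embed into a Hilbert space \cite{Yu,STY}. Gong, Wu and Yu \cite{GWY} have extended the first condition to a class of infinite-dimensional spaces of non-positive curvature. A well-known question is whether Hadamard manifolds coarsely embed into Hilbert space. In this article, we settle the version of this question in which the dimension is not fixed.

Several results point towards a positive answer. Real hyperbolic spaces, including the infinite-dimensional one, embed with the same control functions \cite{FH}. Every Hadamard manifold of pinched negative curvature embeds quasi-isometrically into some real hyperbolic space \cite{BS}, with constants that depend on its dimension. Tian and Yu \cite{TY} recently showed that the main infinite-dimensional examples used for the Novikov conjecture coarsely embed into $L^p$-spaces. Finally, the standard obstruction is not available. Singular CAT(0) spaces may contain expanders \cite{Kon}, but Hadamard manifolds satisfy the same Poincar\'e inequalities on graphs as Hilbert spaces, in every dimension \cite{Gro,IN}.

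We show that the answer is nevertheless negative, even among spaces whose curvature is almost constant. Our infinite-dimensional manifolds are of the following kind.

\begin{definition}\label{def:pinched}
Let $\epsilon>0$. An \emph{$\epsilon$-pinched Hilbert manifold} is an open subset $X$ of a separable Hilbert space, endowed with a complete continuous Riemannian metric, that contains finite-dimensional submanifolds $M_1 \subset M_2 \subset \cdots$ with dense union such that:
\begin{itemize}
\item the metric induced on $M_n$ is smooth, and makes it a Hadamard manifold with sectional curvature in $[-1-\epsilon,-1]$;
\item for all $p,q \in \bigcup_n M_n$, the intrinsic distance $d_{M_n}(p,q)$ converges to $d_X(p,q)$.
\end{itemize}
\end{definition}

Such a space is CAT($-1$), by \cite[Theorem II.3.9]{BH}. Recall that an isometric action is \emph{metrically proper} if, for every point $x$ and every $R$, only finitely many elements move $x$ by at most $R$. Our main result is:

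\begin{thm}\label{thm:Main}
There exists a finitely generated group that does not coarsely embed into a Hilbert space and that, for every $\epsilon>0$, acts metrically properly on an $\epsilon$-pinched Hilbert manifold. In particular, these manifolds do not coarsely embed into a Hilbert space.
\end{thm}

\begin{cor}\label{cor:Finite}
Let $\epsilon>0$. The finite-dimensional Hadamard manifolds with sectional curvature in $[-1-\epsilon,-1]$ do not admit coarse embeddings into Hilbert space with common control functions.
\end{cor}

Both statements are false for $\epsilon=0$, by \cite{FH}. We are not aware of any previous counterexample with bounded curvature, nor of any previous non-embeddable group acting metrically properly on a Hilbert manifold of non-positive curvature.

The idea behind the construction is due to Genevois \cite{Gen}. In order to make a wreath product act on a median space, he replaces the lamplighter with a convex set, which may grow and shrink and which operates all the lamps it contains. The resulting space is his \emph{diadem product}. We replace the lamplighter with a ball, of centre $y$ and radius $r$.

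\begin{definition}\label{def:diadem}
Let $Y,Z$ be separable Hilbert spaces, $S$ a countable set, and $0<\eta \leq 1/100$. For each $s \in S$, let $\Phi_s : Y \to [0,\infty)$ be a smooth function whose Hessian has norm at most $4$. The \emph{Riemannian diadem product} $\W$ is the set of \emph{wreaths} $(r,y,\varphi)$, where
\begin{itemize}
\item $r>0$ and $y \in Y$;
\item $\varphi : S \to Z$ satisfies $\sum_s (2+\Phi_s(0))^{2\eta}\|\varphi(s)\|^2<\infty$,
\end{itemize}
endowed with the Riemannian metric
$$\frac{1}{r^2} \left( dr^2+\|dy\|^2+\sum_{s \in S} \big(1+r^2+\Phi_s(y)\big)^{2\eta}\, \|d\varphi(s)\|^2 \right).$$
\end{definition}

One should think of $\Phi_s(y)$ as the squared distance from $y$ to the set of places where the lamp $s$ can be operated. This set need not be bounded or convex, which allows us to deal with arbitrary \emph{permutational wreath products}. Given groups $A,H$ and an $H$-set $S$, this is the group $A \wr_S H = \left( \bigoplus_S A \right) \rtimes H$; when $S=H$, we write $A \wr H$. A group is \emph{a-T-menable} if it acts metrically properly on a Hilbert space.

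\begin{thm}\label{thm:Permutational}
Let $A,H$ be two countable a-T-menable groups and $S$ a countable $H$-set. For every $\epsilon>0$, the group $A \wr_S H$ acts metrically properly on an $\epsilon$-pinched Hilbert manifold.
\end{thm}

For $\epsilon=0$, this would say that $A \wr_S H$ is a-T-menable. Cornulier, Stalder and Valette proved this for $S=H$ and conjectured it in general \cite{CSV}, and Chifan and Ioana disproved the conjecture \cite{CI}. Theorem~\ref{thm:Permutational} shows that it becomes true as soon as the curvature is allowed to vary. Theorem~\ref{thm:Main} follows by applying this to a permutational wreath product constructed by Arzhantseva and Tessera \cite{AT}.

A variant of the construction works over any \emph{Hadamard space}, i.e.\ any complete CAT(0) space. It yields the CAT(0) analogue of the stability theorems of \cite{CSV,Gen}, which only reach a-T-menable groups.

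\begin{thm}\label{thm:Wreath}
If $A$ and $H$ act metrically properly on Hadamard spaces, then so does $A \wr H$.
\end{thm}

It also applies to extensions. We call a Hadamard space \emph{tame} if it carries a Lipschitz semiconcave function that tends to infinity at infinity (see Section~\ref{section:balls}). Hilbert spaces, Hadamard manifolds with curvature bounded below, cocompact piecewise Euclidean CAT(0) complexes with finitely many shapes, and finite products of these, are tame.

\begin{thm}\label{thm:Extension}
Let $1 \to N \to G \to Q \to 1$ be an exact sequence of groups. If $N$ acts metrically properly on a Hadamard space and $Q$ acts metrically properly on a tame Hadamard space, then $G$ acts metrically properly on a Hadamard space.
\end{thm}

For instance, every iterated extension of a-T-menable groups and discrete subgroups of $\mathrm{GL}_n(\R)$ acts metrically properly on a Hadamard space. This includes all countable poly-free groups. By contrast, an extension of two a-T-menable groups need not be a-T-menable, nor even coarsely embeddable into a Hilbert space \cite{AT}.

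Two questions are not answered here. We do not decide whether a single finite-dimensional Hadamard manifold can fail to embed; its curvature could not be negatively pinched, by \cite{BS}. And we do not know whether tameness can be removed from Theorem~\ref{thm:Extension}.

\section{Warm up}

This section is only meant to motivate Definition~\ref{def:diadem}, and it is not used later. We consider the group $\Z \wr \Z$.

Let the lamplighter occupy a position $y \in \R$, and let the $n$th lamp take a value $z_n \in \R$. For the action to be proper, distant lamps must be expensive. This suggests a metric of the form
$$dy^2+\sum_{n \in \Z} f_n(y)^2\, dz_n^2, \qquad \text{with for instance } f_n(y)=\cosh(y-n).$$
With a single lamp, this is the hyperbolic plane. With two lamps $m<n$, the plane spanned by $\partial/\partial z_m$ and $\partial/\partial z_n$ has curvature $-f_m'f_n'/(f_mf_n)$, which is positive when $m<y<n$. The trouble is that the two lamps pull the lamplighter in opposite directions.

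Now replace the point $y$ with the interval $[y-r,y+r]$, in the spirit of \cite{Gen}. There is a move that helps with all the lamps at once, namely enlarging the interval. We give the space of intervals the hyperbolic metric $(dr^2+dy^2)/r^2$, and we set
$$f_n(r,y)= \frac{1}{r} \left( 1+r^2+(y-n)^2 \right)^{\eta}.$$
All the lamps inside the interval cost about the same, and those outside cost more. When $\eta$ is small, all the gradients $\nabla \log f_n$ are close to $-\nabla \log r$. So the lamps pull in almost the same direction, and the curvature is almost $-1$. On the other hand, suppose that we start from $(r,y)=(1,0)$ and change the $n$th lamp by one. Whether we travel, grow, or operate the lamp from afar, we pay at least a constant multiple of $\eta \log |n|$. So the action is still proper.

The only property of the functions $(y-n)^2$ that matters for the curvature is that they are non-negative with bounded second derivative. This is why we shall be able to replace the point $n$ with an orbit of the stabiliser of a lamp.

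\section{Riemannian diadem products}

\subsection{Preliminaries}

We need a curvature formula and a smoothing procedure. The former is the standard extension to several factors of a computation of Bishop and O'Neill \cite{BO}.

\begin{lemma}\label{lem:curvature}
Let $(B,g)$ be a finite-dimensional Riemannian manifold and $f_1, \ldots, f_k$ positive smooth functions on $B$. Every sectional curvature of the metric $g+\sum_j f_j^2 dz_j^2$ on $B \times \R^k$ is a convex combination of numbers of the following types:
\begin{itemize}
\item sectional curvatures of $B$;
\item $-\Hess f_j(u,u)/f_j$, where $u$ is a unit vector tangent to $B$;
\item $-\langle \nabla \log f_j, \nabla \log f_l \rangle$, where $j \neq l$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $e_j=f_j^{-1}\partial/\partial z_j$. For vector fields $U,V$ on $B$, the Koszul formula gives
$$\nabla_UV=\nabla^B_UV, \quad \nabla_Ue_j=0, \quad \nabla_{e_j}U=U(\log f_j)e_j, \quad \nabla_{e_j}e_l=-\delta_{jl}\nabla \log f_j.$$
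It follows that the curvature operator preserves the orthogonal decomposition
$$\Lambda^2TB \oplus \bigoplus_j (TB \wedge e_j) \oplus \bigoplus_{j<l} \R\, e_j \wedge e_l.$$
On the three kinds of summands, it is given respectively by the curvature operator of $B$, by $-\Hess f_j/f_j$, and by $-\langle \nabla \log f_j,\nabla \log f_l \rangle$. The component in $\Lambda^2TB$ of a decomposable bivector is decomposable. So the conclusion follows by evaluating the curvature operator on a decomposable bivector of norm one.
\end{proof}

The next lemma is a smooth variant of the regularisation of Lasry and Lions \cite{LL}. It is essential that the bound does not depend on the dimension or on the set $O$.

\begin{lemma}\label{lem:smoothing}
Let $Y$ be a Hilbert space. To every non-empty subset $O \subset Y$ that has finitely many points in each ball, one can associate a smooth function $\Phi_O$ on $Y$ such that
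$$\Phi_O(y) \geq d(y,O)^2, \qquad \|D^2\Phi_O\| \leq 4, \qquad \Phi_{hO}(hy)=\Phi_O(y)$$
for all $y \in Y$ and all isometries $h$ of $Y$.
\end{lemma}

\begin{proof}
Fix a smooth convex function $\chi : \R \to \R$ that vanishes on $(-\infty,0]$, has positive derivative on $(0,\infty)$, and satisfies $\chi(1)=1$. Set
$$F(y,\tau)=\sum_{o \in O} \chi\left(\tau-\|y-o\|^2\right).$$
The sum is finite on bounded sets, so $F$ is smooth. We have $\partial_\tau F>0$ wherever $F>0$. Moreover, $F(y,\tau)$ vanishes for $\tau \leq d(y,O)^2$ and is at least $1$ for $\tau=d(y,O)^2+1$. Hence the equation $F(y,\tau)=1$ has a unique solution $\tau=\nu(y)$, it satisfies $\nu(y) \geq d(y,O)^2$, and $\nu$ is smooth by the implicit function theorem.

The subgraph of $y \mapsto \nu(y)-\|y\|^2$ is
$$\left\{ (y,\tau) \ \Big| \ \sum_{o \in O} \chi\left( \tau+2\langle y,o \rangle-\|o\|^2 \right) \leq 1 \right\},$$
which is convex. Therefore $D^2\nu \leq 2$. Now define
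$$\Phi_O(y)=\max_{p \in Y} \left( \nu(p)-2\|y-p\|^2 \right).$$
The function being maximised has Hessian at most $-2$, so it has a unique maximum point $p(y)$, characterised by $\nabla\nu(p)=4(p-y)$. The operator $4-D^2\nu \geq 2$ is invertible. By the implicit function theorem, $p$ is smooth, and its derivative $Dp=4(4-D^2\nu)^{-1}$ is self-adjoint with $0 \leq Dp \leq 2$. Since $\nabla\Phi_O(y)=4(p(y)-y)$, we get $-4 \leq D^2\Phi_O \leq 4$.

Taking $p=y$ shows that $\Phi_O \geq \nu \geq d(\cdot,O)^2$. Finally, the definitions of $\nu$ and $\Phi_O$ only involve distances, so they are compatible with isometries.
\end{proof}

\subsection{The space of balls}

Until the end of this section, we fix $Y,Z,S,\eta$ and $(\Phi_s)$ as in Definition~\ref{def:diadem}. The \emph{space of balls} of $Y$ is
$$\B(Y)=(0,\infty) \times Y, \quad \text{with the metric } g=\frac{dr^2+\|dy\|^2}{r^2}.$$
This is a real hyperbolic space. We use the basepoint $b_0=(1,0)$. The \emph{cost} of the lamp $s$ is the function
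$$f_s(r,y)=\frac{1}{r} \left( 1+r^2+\Phi_s(y) \right)^\eta$$
on $\B(Y)$, so that the metric of $\W$ is $g+\sum_s f_s^2\|d\varphi(s)\|^2$.

\begin{lemma}\label{lem:costs}
For all $s,s' \in S$, the following estimates hold with respect to $g$:
$$|\nabla \log f_s| \leq 2, \qquad \left| \frac{\Hess f_s}{f_s}-g \right| \leq 24\eta, \qquad \left| \langle \nabla \log f_s,\nabla \log f_{s'} \rangle-1 \right| \leq 24 \eta.$$
\end{lemma}

\begin{proof}
We write $D$ and $\|\cdot\|$ for the flat derivative and the flat norm on $\R \times Y$. Since $\Phi_s \geq 0$ and $D^2\Phi_s \leq 4$, Taylor's formula gives
$$0 \leq \Phi_s\left(y-\tfrac14 D\Phi_s(y)\right) \leq \Phi_s(y)-\tfrac18\|D\Phi_s(y)\|^2.$$
So the function $U=1+r^2+\Phi_s(y)$ satisfies $\|DU\|^2 \leq 8U$ and $\|D^2U\| \leq 4$. Set $\psi=\log U$. Since $r^2 \leq U$, the norms with respect to $g$ satisfy
$$|d\psi| = r\frac{\|DU\|}{U} \leq 3, \qquad |D^2\psi| \leq r^2\left( \frac{\|D^2U\|}{U}+\frac{\|DU\|^2}{U^2} \right) \leq 12.$$
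Set $\beta=-\log r$, so that $\log f_s=\beta+\eta\psi$ and $|d\beta|=1$. The first and third estimates follow, because $1+3\eta \leq 2$ and $6\eta+9\eta^2 \leq 24\eta$.

The metric $g$ is $e^{2\beta}$ times the flat metric, so every smooth function $u$ satisfies
\begin{equation}\label{eq:hessian}
\Hess u=D^2u-d\beta \otimes du-du \otimes d\beta+\langle \nabla\beta,\nabla u \rangle g.
\end{equation}
In particular, $\Hess \beta=g-d\beta^2$. We deduce that
$$\frac{\Hess f_s}{f_s}=\Hess\beta+\eta\Hess\psi+(d\beta+\eta\, d\psi)^2=g+\eta D^2\psi+\eta\langle \nabla\beta,\nabla\psi \rangle g+\eta^2 d\psi^2.$$
The last three terms have total norm at most $12\eta+3\eta+9\eta^2 \leq 24\eta$.
\end{proof}

\subsection{The space of wreaths}

The goal of this subsection is the following statement.

\begin{prop}\label{prop:pinched}
Let $\epsilon>0$. If $\frac{1+24\eta}{1-24\eta} \leq 1+\epsilon$, then $\W$ is an $\epsilon$-pinched Hilbert manifold once its metric tensor is multiplied by $1-24\eta$.
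\end{prop}

Let $L$ be the separable Hilbert space of the maps $\varphi : S \to Z$ for which
$$\|\varphi\|_L^2=\sum_s f_s(b_0)^2\|\varphi(s)\|^2$$
is finite. Then $\W=\B(Y) \times L$ is open in $\R \times Y \times L$. By Lemma~\ref{lem:costs},
\begin{equation}\label{eq:ratio}
e^{-2d(b,b')} \leq \frac{f_s(b)}{f_s(b')} \leq e^{2d(b,b')} \text{ for all $b,b' \in \B(Y)$ and $s \in S$.}
\end{equation}
Thus, the metric of $\W$ is a norm-continuous field of inner products, each equivalent to that of $\R \times Y \times L$. We denote by $\delta$ the associated length distance.

\begin{lemma}\label{lem:complete}
The space $(\W,\delta)$ is complete. Moreover, if $\delta((b_0,0),(b,\varphi))<R$, then $d(b_0,b)<R$ and $\|\varphi\|_L \leq Re^{2R}$.
\end{lemma}

\begin{proof}
The projection $\W \to \B(Y)$ does not increase lengths. So a path of length less than $R$ starting from $(b_0,0)$ stays above the ball of radius $R$ around $b_0$. There, $f_s \geq e^{-2R}f_s(b_0)$ by \eqref{eq:ratio}. This proves the second assertion.

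Above any ball of $\B(Y)$, the coordinate $r$ is bounded away from $0$ and $\infty$, and the metric is uniformly equivalent to the flat one. The terms of a Cauchy sequence are eventually joined by short paths that lie above a fixed ball. So the sequence is Cauchy in $\R \times Y \times L$, with $r$ bounded below. Hence it converges in $\W$, for the flat norm and therefore for $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pinched}.]
Choose increasing sequences of finite-dimensional subspaces $Y_n \subset Y$ and $Z_n \subset Z$ with dense unions, and finite sets $S_n$ increasing to $S$. Let
$$M_n=\B(Y_n) \times Z_n^{S_n} \subset \W.$$
The union of the $M_n$ is dense. With its induced metric, $M_n$ is the Riemannian diadem product associated to $Y_n,Z_n,S_n$ and to the restrictions of the $\Phi_s$, whose Hessians still have norm at most $4$. So $M_n$ is smooth and simply connected, it is complete by Lemma~\ref{lem:complete}, and Lemma~\ref{lem:costs} applies to it.

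After choosing an orthonormal basis of $Z_n$, the metric of $M_n$ has the form considered in Lemma~\ref{lem:curvature}, with base the hyperbolic space $\B(Y_n)$ and with each $f_s$ repeated $\dim Z_n$ times. By Lemma~\ref{lem:costs}, the three types of numbers in Lemma~\ref{lem:curvature} lie in $[-1-24\eta,-1+24\eta]$. Hence so do the sectional curvatures of $M_n$. After rescaling, they lie in $[-1-\epsilon,-1]$.

It remains to compare distances. Clearly $d_{M_n} \geq \delta$. Let $\gamma$ be a piecewise $C^1$ path in $\W$ between two points of some $M_m$, and let $P_n$ be the orthogonal projection of $\R \times Y \times L$ onto $\R \times Y_n \times Z_n^{S_n}$. For $n \geq m$, the path $P_n\gamma$ lies in $M_n$ and has the same endpoints as $\gamma$. The $P_n$ converge strongly to the identity, hence uniformly on compact sets. So $P_n\gamma \to \gamma$ and $P_n\gamma' \to \gamma'$ uniformly. By \eqref{eq:ratio}, the length of $P_n\gamma$ converges to the length of $\gamma$. Therefore $d_{M_n} \to \delta$.
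\end{proof}

\section{Coarse embeddings into Hilbert spaces}

We now make permutational wreath products act on Riemannian diadem products, and we deduce our main result.

\begin{proof}[Proof of Theorem \ref{thm:Permutational}.]
Let $H$ and $A$ act metrically properly by affine isometries on separable Hilbert spaces $Y$ and $Z$. After replacing $Z$ with $Z \oplus \ell^2(A)$ and moving the origin to $(0,\delta_1)$, we can assume that
\begin{equation}\label{eq:separated}
\|a \cdot 0\| \geq 1 \text{ for every non-trivial $a \in A$.}
\end{equation}
Fix representatives $s_1,s_2,\ldots$ of the $H$-orbits in $S$. For $s$ in the orbit of $s_i$, set
$$O_s=\{ h \cdot 0 \mid h \in H, \ hs_i=s \} \subset Y \quad \text{and} \quad \Phi_s=i+\Phi_{O_s}.$$
Lemma~\ref{lem:smoothing} applies to $O_s$ because the action of $H$ is metrically proper. Since $O_{hs}=hO_s$, we have $\Phi_{hs}(hy)=\Phi_s(y)$.

We claim that, for every $R$, only finitely many $s$ satisfy $\Phi_s(0) \leq R$. Indeed, such an $s$ can be written as $hs_i$ with $i \leq R$ and $\|h \cdot 0\|^2 \leq R$, and there are finitely many choices for $i$ and $h$.

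Choose $\eta$ as in Proposition~\ref{prop:pinched}, and let $\W$ be the corresponding Riemannian diadem product. The group $H$ acts isometrically on $\B(Y)$ by $h(r,y)=(r,hy)$, and $f_{hs}(hb)=f_s(b)$. We let $((a_s),h) \in A \wr_S H$ act on $\W$ by
$$((a_s),h) \cdot (b,\varphi)=\left( hb, \ s \mapsto a_s \cdot \varphi(h^{-1}s) \right).$$
By \eqref{eq:ratio}, and because almost all the $a_s$ are trivial, this is a continuous affine bijection of $\W$. It preserves the Riemannian metric, so we have defined an isometric action.

Suppose that $((a_s),h)$ moves $(b_0,0)$ by less than $R$. By Lemma~\ref{lem:complete},
$$2\,\mathrm{arcsinh}\left( \|h \cdot 0\|/2 \right)=d(b_0,hb_0)<R \quad \text{and} \quad \sum_s (2+\Phi_s(0))^{2\eta}\|a_s \cdot 0\|^2 \leq R^2e^{4R}.$$
The first inequality leaves finitely many possibilities for $h$. Together with \eqref{eq:separated} and our claim, the second one confines the support of $(a_s)$ to a finite set that only depends on $R$. It also bounds each $\|a_s \cdot 0\|$, which leaves finitely many possibilities for each $a_s$. Thus, the action is metrically proper.
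\end{proof}

The group in Theorem~\ref{thm:Main} is provided by the following result.

\begin{thm}[{\cite[Theorem 1]{AT}}]\label{thm:AT}
There exist a finitely generated a-T-menable group $H$ and a quotient $G$ of $H$ such that the finitely generated group $(\Z/2\Z) \wr_G H$ does not coarsely embed into a Hilbert space.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:Main}.]
Let $W$ be the group given by Theorem~\ref{thm:AT}. By Theorem~\ref{thm:Permutational}, for every $\epsilon>0$ it acts metrically properly on an $\epsilon$-pinched Hilbert manifold $X$. Since $W$ is finitely generated, its orbit maps are coarse embeddings $W \to X$. So $X$ does not coarsely embed into a Hilbert space either.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Finite}.]
Let $X$ be an $\epsilon$-pinched Hilbert manifold given by Theorem~\ref{thm:Main}, and let $(M_n)$ be as in Definition~\ref{def:pinched}. Assume that there are coarse embeddings $\phi_n$ of the $M_n$ into Hilbert spaces with common control functions $\rho_\pm$. We normalise them to vanish at a fixed point of $M_1$. Their ultralimit is a map $\phi$ from $\bigcup_n M_n$ to a Hilbert space. Since $d_X(p,q) \leq d_{M_n}(p,q) \leq d_X(p,q)+1$ for large $n$, it satisfies
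$$\rho_-(d_X(p,q)) \leq \|\phi(p)-\phi(q)\| \leq \rho_+(d_X(p,q)+1).$$
As $\bigcup_n M_n$ is dense, $X$ coarsely embeds into a Hilbert space, a contradiction.
\end{proof}

\section{Actions on Hadamard spaces}

In this section, we carry out the construction over an arbitrary Hadamard space. Given length spaces $B,Z$ and a continuous function $f : B \to (0,\infty)$, the \emph{warped product} $B \times_f Z$ is the set $B \times Z$ with the length distance in which a Lipschitz path $(\gamma,\zeta)$ has length $\int (|\gamma'|^2+f(\gamma)^2|\zeta'|^2)^{1/2}$. Here, $|\cdot'|$ denotes the metric speed. The following theorem replaces Lemma~\ref{lem:curvature}.

\begin{thm}[{Alexander--Bishop \cite{AB}}]\label{thm:AB}
Let $B,Z$ be Hadamard spaces and $f : B \to (0,\infty)$ a convex function that is Lipschitz and bounded away from zero on bounded sets. Then $B \times_f Z$ is a Hadamard space.
\end{thm}

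\subsection{Balls and costs}\label{section:balls}

Let $Y$ be a Hadamard space. A function $\rho : Y \to \R$ is \emph{$C$-semiconvex} if $x \mapsto \rho(\gamma(x))+Cx^2/2$ is convex for every unit-speed geodesic $\gamma$. It is \emph{semiconcave} if $-\rho$ is $C$-semiconvex for some $C$. We call $\rho$ a \emph{potential} if it is $1$-Lipschitz and $1$-semiconvex.

The space of balls $\B(Y)=(0,\infty) \times Y$ is defined as before. In the coordinate $t=-\log r$, it is the warped product $\R \times_{e^t} Y$, so it is a Hadamard space. For a geodesic segment $J \subset Y$, the nearest-point projection onto $J$ induces a $1$-Lipschitz retraction onto $(0,\infty) \times J$. So this subset is convex, and it is isometric to a vertical strip in the upper half-plane. Any two points of $\B(Y)$ lie in such a strip.

To a potential $\rho$, we associate the function
$$v_\rho(r,y)=e^{\rho(y)-\kappa(r)}, \quad \text{where } \kappa(r)=\frac{r^2}{2}+\log r.$$
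Notice that $\kappa' \geq 1$, and that $\log v_\rho$ is Lipschitz on bounded sets.

\begin{lemma}\label{lem:convex}
For every potential $\rho$, the function $v_\rho$ is convex on $\B(Y)$.
\end{lemma}

\begin{proof}
It suffices to work in a strip $(0,\infty) \times J$, with arc-length coordinate $x$ on $J$. There, $\rho$ is a supremum of functions of the form $\alpha x+c-x^2/2$, so we may assume that $\rho$ is one of them. Write $v=v_\rho=e^u$. By \eqref{eq:hessian},
$$\frac{\Hess v}{v}=du^2+\frac{2}{r}\,dr\,du-dx^2-\kappa''dr^2+\frac{\kappa'}{r}\left( dx^2+dr^2 \right).$$
Since $\kappa'/r=1+1/r^2$ and $\kappa''=1-1/r^2$, the right-hand side equals
$$\left( du+\frac{dr}{r} \right)^2+\frac{dx^2+dr^2}{r^2} \geq 0. \qedhere$$
\end{proof}

The next lemma expresses the fact that all the lamps pull in the same direction.

\begin{lemma}\label{lem:coherent}
Let $\rho,\sigma$ be two potentials, $b \in \B(Y)$ a point, and $b'$ its nearest-point projection onto a sublevel set $C$ of $v_\rho$. Then $v_\sigma(b') \leq v_\sigma(b)$.
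\end{lemma}

\begin{proof}
Write $b=(r,y)$ and $b'=(r',y')$. Assume first that $y=y'$. Since $C$ contains $[r',\infty) \times \{y'\}$, we have $r \leq r'$, and the conclusion is clear.

Otherwise, we work in the strip above $[y',y]$, where $x$ denotes the distance from $y'$. Since $\rho$ is $1$-Lipschitz and $\kappa' \geq 1$, the Euclidean segment that leaves $b'$ in the direction $(dx,dr)=(1,1)$ lies in $C$. Let $(\xi,\zeta)$ be the initial velocity of the geodesic from $b'$ to $b$, so that $\xi \geq 0$. Because $b'$ is the point of $C$ nearest to $b$, the first variation formula gives $\xi+\zeta \leq 0$. So the right derivative of $\log v_\sigma$ along this geodesic at $b'$ is at least
$$-\xi-\kappa'(r')\zeta \geq -\xi-\zeta \geq 0.$$
We conclude from the convexity of $v_\sigma$ that $v_\sigma(b) \geq v_\sigma(b')$.
\end{proof}

We also record the examples of tame spaces mentioned in the introduction.

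\begin{lemma}\label{lem:tame}
The following Hadamard spaces, and their finite products, are tame:
\begin{itemize}
\item Hilbert spaces, and Hadamard manifolds with curvature bounded below;
\item piecewise Euclidean CAT(0) complexes with finitely many shapes and cocompact isometry group.
\end{itemize}
\end{lemma}

\begin{proof}
For a product, add the functions given by the factors. Now fix $y_0 \in Y$. In the first case, take $\rho=(1+d(y_0,\cdot)^2)^{1/2}$, whose Hessian is bounded by the Hessian comparison theorem.

In the second case, every point $p$ is the centre of a ball of some radius $2a \leq 2$ that is isometric to a ball around the apex of a Euclidean cone \cite[Theorem I.7.39]{BH}. Along the unit-speed geodesics of this ball, $d(p,\cdot)^2$ has second derivative $2$. So the function $8\max(0,1-d(p,\cdot)^2/a^2)$ is Lipschitz and semiconvex on $Y$. By cocompactness, the translates of finitely many such functions form a family $(\theta_j)$ with $\sup_j \theta_j>4$ everywhere. These functions are uniformly Lipschitz and uniformly semiconvex, they take values in $[0,8]$, and $\theta_j$ vanishes outside an open ball of radius $1$ around some point $p_j$. Set
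$$\rho(y)=\inf \left\{ d(y_0,p_j)-\theta_j(y) \mid d(y,p_j) \leq 2 \right\} \geq d(y_0,y)-10.$$
Some term of the infimum is smaller than $d(y_0,y)-3$, whereas those with $d(y,p_j) \geq 1$ are at least $d(y_0,y)-2$. Therefore, on the ball of radius $1/2$ around any point $y_1$, the infimum can be taken over the fixed set $\{ j \mid d(y_1,p_j) \leq 3/2 \}$. So $\rho$ is locally an infimum of uniformly Lipschitz and uniformly semiconcave functions. Hence it is Lipschitz and semiconcave.
\end{proof}

\subsection{Singular diadem products}

Fix Hadamard spaces $Y,Z$, a point $o \in Z$, a countable family of potentials $(\rho_s)_{s \in S}$ on $Y$, and a convex non-decreasing function $\Psi : (0,\infty) \to (0,\infty)$. From now on, the cost of the lamp $s$ is
$$f_s=\Psi \circ v_{\rho_s}.$$
This function is convex by Lemma~\ref{lem:convex}. It is Lipschitz and bounded away from zero on bounded sets. For a finite set $F \subset S$, let $\W_F$ be the set $\B(Y) \times Z^F$ with the length distance $\delta_F$ in which a Lipschitz path $(\gamma,(\zeta_s))$ has length
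\begin{equation}\label{eq:length}
\int \Big( |\gamma'|^2+\sum_{s \in F} f_s(\gamma)^2|\zeta_s'|^2 \Big)^{1/2}.
\end{equation}
On small balls, $\delta_F$ is almost isometric to a product metric with constant weights. So the integrand is the metric speed for $\delta_F$, and $\W_{F \cup \{j\}}=\W_F \times_{f_j} Z$ for every $j \notin F$.

\begin{lemma}\label{lem:finiteCAT}
For every finite $F \subset S$, the space $\W_F$ is a Hadamard space.
\end{lemma}

\begin{proof}
We argue by induction on $|F|$, starting from $\W_\emptyset=\B(Y)$. By Theorem~\ref{thm:AB}, it suffices to show that, if $\W_F$ is a Hadamard space and $j \notin F$, then $f_j$ is convex on $\W_F$.

Let $E \subset \B(Y) \times \R$ be the epigraph of $f_j$. It is closed and convex, so the nearest-point projection $(b,\tau) \mapsto (b',\tau')$ onto $E$ is $1$-Lipschitz. Consider the sublevel set $C=\{ v_{\rho_j} \leq v_{\rho_j}(b') \}$. Since $C \times \{\tau'\} \subset E$, the point $b'$ is the projection of $b$ onto $C$. By Lemma~\ref{lem:coherent}, we get $f_s(b') \leq f_s(b)$ for every $s$.

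It follows from \eqref{eq:length} that the map $(b,\varphi,\tau) \mapsto (b',\varphi,\tau')$ does not increase lengths in $\W_F \times \R$. It is therefore a $1$-Lipschitz retraction onto the epigraph of $f_j : \W_F \to \R$. In a uniquely geodesic space, the image of such a retraction is convex. So $f_j$ is convex on $\W_F$.
\end{proof}

Let $\W$ be the set of the pairs $(b,\varphi) \in \B(Y) \times Z^S$ such that
$$\sum_s f_s(c)^2d(o,\varphi(s))^2<\infty \text{ for every $c \in \B(Y)$.}$$
We set
$$\delta((b,\varphi),(b',\varphi'))=\sup_{F \subset S \text{ finite}} \delta_F\left( (b,\varphi|_F),(b',\varphi'|_F) \right).$$

\begin{prop}\label{prop:singular}
The function $\delta$ is a distance, and the completion of $(\W,\delta)$ is a Hadamard space. Moreover, if $\delta((b,\varphi),(b',\varphi'))<R$, then
$$d(b,b')<R \quad \text{and} \quad m_s \cdot d(\varphi(s),\varphi'(s))<R \text{ for every $s \in S$,}$$
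where $m_s>0$ is the infimum of $f_s$ on the ball of radius $R$ around $b$.
\end{prop}

\begin{proof}
A path of length less than $R$ in $\W_{\{s\}}$ that starts above $b$ stays above the ball of radius $R$ around $b$. This gives the second assertion, and shows that $\delta$ separates points. By first moving the lamps and then the ball, we get
$$\delta((b,\varphi),(b',\varphi')) \leq \Big( \sum_s f_s(b)^2d(\varphi(s),\varphi'(s))^2 \Big)^{1/2}+d(b,b').$$
So $\delta$ is finite, and the pairs $(b,\varphi)$ with $\varphi=o$ outside a finite set are dense.

For $F \subset F'$, the projection $\W_{F'} \to \W_F$ and the inclusion $\W_F \to \W_{F'}$ given by extending by $o$ are both $1$-Lipschitz. Hence each $\W_F$ embeds isometrically into $\W$. By Lemma~\ref{lem:finiteCAT}, $\W$ contains a dense directed union of CAT(0) spaces. So its completion is a Hadamard space.
\end{proof}

\subsection{Proper actions}

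Let a group act on $Y$ and on $S$ in such a way that $\rho_{hs}(hy)=\rho_s(y)$, and let $(\alpha_s)_{s \in S}$ be isometries of $Z$. The map
\begin{equation}\label{eq:action}
(b,\varphi) \mapsto \left( hb, \ s \mapsto \alpha_s\varphi(h^{-1}s) \right)
\end{equation}
induces an isometry $\W_F \to \W_{hF}$ for every finite $F$. Consequently, it sends $\W$ isometrically into itself as soon as
\begin{equation}\label{eq:summable}
\sum_s f_s(c)^2d(o,\alpha_so)^2<\infty \text{ for every $c \in \B(Y)$.}
\end{equation}
In both proofs below, we fix $y_0 \in Y$, and we use as a basepoint $w_0=(b_0,o)$, where $b_0=(1,y_0)$ and where $o$ stands for the constant map. Recall that $d(b_0,hb_0)=2\,\mathrm{arcsinh}(d(y_0,hy_0)/2)$.

\begin{proof}[Proof of Theorem \ref{thm:Wreath}.]
Let $H$ and $A$ act metrically properly on Hadamard spaces $Y$ and $Z$. After replacing $Z$ with $Z \times \ell^2(A)$, we can choose $o \in Z$ such that $d(o,ao) \geq 1$ for every non-trivial $a \in A$. Take $S=H$, $\Psi=\mathrm{id}$, and $\rho_s=d(\cdot,sy_0)$, which is convex and $1$-Lipschitz. The group $A \wr H$ acts on $\W$ by \eqref{eq:action}, the sums \eqref{eq:summable} having finitely many non-zero terms. This action extends to the completion.

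Suppose that $((a_s),h)$ moves $w_0$ by less than $R$. By Proposition~\ref{prop:singular}, there are finitely many possibilities for $h$. On the ball of radius $R$ around $b_0$, both $|\log r|$ and $d(y,y_0)$ are bounded. So there is a constant $c_R>0$ such that $m_s \geq c_Re^{d(y_0,sy_0)}$ for every $s$. Hence
$$c_R\,e^{d(y_0,sy_0)}\,d(o,a_so)<R \text{ for every $s \in H$.}$$
This confines the support of $(a_s)$ to a finite set, and leaves finitely many possibilities for each $a_s$.
\end{proof}

For an extension, a single element changes infinitely many lamps. So we reverse the roles, and we make distant lamps cheap instead of expensive. This is where tameness is needed.

\begin{proof}[Proof of Theorem \ref{thm:Extension}.]
Let $N$ act metrically properly on a Hadamard space $Z$, fix $o \in Z$, and let $Q$ act metrically properly on a tame Hadamard space $Y$. All three groups are countable. After multiplying the function given by tameness by a small constant, we get a function $\rho$ on $Y$ that tends to infinity at infinity and such that $-\rho$ is a potential. Take $S=Q$ and $\rho_q(y)=-\rho(q^{-1}y)$.

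Write $g \mapsto \bar{g}$ for the map $G \to Q$, and fix a set-theoretic section $\sigma : Q \to G$ with $\sigma(1)=1$. As in the Kaloujnine--Krasner embedding, set
$$n(g,q)=\sigma(q)^{-1}\,g\,\sigma(\bar{g}^{-1}q) \in N.$$
Since $n(gg',q)=n(g,q)\,n(g',\bar{g}^{-1}q)$, the formula \eqref{eq:action} with $h=\bar{g}$ and $\alpha_q=n(g,q)$ defines an action of $G$ on $\B(Y) \times Z^Q$.

We now choose $\Psi$ so that \eqref{eq:summable} holds. If $Q$ is finite, take $\Psi=\mathrm{id}$. Otherwise, enumerate $G=\{g_1,g_2,\ldots\}$ and $Q=\{q_1,q_2,\ldots\}$, and set
$$D_k=1+\max_{i \leq k} d(o,n(g_i,q_k)o), \qquad a_k=e^{-\rho(q_k^{-1}y_0)/2}.$$
Because the action of $Q$ is metrically proper, $a_k \to 0$. So, for each $m \geq 1$, we can choose $0<c_m \leq 2^{-m}$ such that $c_ma_k \leq 2^{-m-k}/D_k$ for the finitely many $k$ with $a_k>1/m$. The function
$$\Psi(x)=\sum_{m \geq 1} c_m\max(0,x-1/m)$$
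is convex, non-decreasing and positive on $(0,\infty)$, and it satisfies $\Psi(a_k) \leq 2^{-k}/D_k$.

Fix $c \in \B(Y)$. Since $\rho$ is $1$-Lipschitz, there is a constant $K$ depending only on $c$ such that $v_{\rho_{q_k}}(c) \leq Ka_k^2$ for every $k$. For large $k$, this is at most $a_k$. Hence, for every $g \in G$ and all large $k$,
$$f_{q_k}(c)\,d(o,n(g,q_k)o) \leq \Psi(a_k)D_k \leq 2^{-k}.$$
This proves \eqref{eq:summable}. So $G$ acts isometrically on $\W$, and on its completion.

Finally, suppose that $g$ moves $w_0$ by less than $R$. By Proposition~\ref{prop:singular}, there are finitely many possibilities for $\bar{g}$. Applying the same proposition to the lamp $1 \in Q$ bounds $d(o,n(g,1)o)$ in terms of $R$. So there are finitely many possibilities for $n(g,1)=g\,\sigma(\bar{g}^{-1})$, and therefore for $g$. Thus, the action is metrically proper.
\end{proof}

\end{document}
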